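# Euler system divisibilities without error terms or rank-one elements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Loeffler and Zerbes showed that an analytic Euler system bounds Pottharst's Selmer groups up to two local error terms, for crystalline representations with large image. They conjectured that the error terms can be removed. We prove this conjecture, for all representations, crystalline or not. We also remove the need for a Galois element with rank-one coinvariants. Our only hypotheses are that the representation is absolutely irreducible and that some element fixing $\mu_{p^\infty}$ has no fixed vector. The proof uses no Kolyvagin derivatives. We patch tame characters until the Selmer complex is given by a generic matrix, and then apply Cramer's rule.

## 1. Introduction

Fix an odd prime $p$, a finite extension $E/\mathbf Q_p$ with ring of integers $\mathcal O$, and a finite set of primes $\Sigma\ni p$. Let $G_S$ be the Galois group of the maximal extension of $\mathbf Q$ unramified outside $S\cup\{\infty\}$, and let $\iota$ be a complex conjugation. Put $\mathbf Q_\infty=\mathbf Q(\mu_{p^\infty})$ and $\Gamma=\operatorname{Gal}(\mathbf Q_\infty/\mathbf Q)$. Let $\mathcal H$ be the algebra of analytic functions on the character space of $\Gamma$. For $m$ squarefree and prime to $\Sigma$, let $\mathbf Q(m)$ be the maximal $p$-extension of $\mathbf Q$ in $\mathbf Q(\mu_m)$, with group $\Delta_m$. Frobenius elements $\mathrm{Fr}$ are arithmetic.

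Let $V$ be an $E$-linear representation of $G_\Sigma$ with a stable lattice $T$. Let $\mathcal D$ be its $(\varphi,\Gamma)$-module over the Robba ring, $\mathcal D^+\subset\mathcal D$ a saturated submodule, and $\mathcal D^-=\mathcal D/\mathcal D^+$. Write
$$\widetilde H^i=\widetilde H^i_{\rm an}(\mathbf Q_\infty,V,\mathcal D^+)$$
for the cohomology of Pottharst's Selmer complex [Po], with unramified conditions away from $p$.

Following [LZ25, §7.3], an *analytic Euler system with local condition $\mathcal D^+$* is a family of classes $c_m\in H^1_{\rm Iw}(\mathbf Q_\infty\mathbf Q(m),T)\otimes_{\mathcal O[[\Gamma]]}\mathcal H$ with three properties.

* The norm of $c_{m\ell}$ is $P_\ell(\mathrm{Fr}_\ell^{-1})c_m$, where $P_\ell(X)=\det(1-X\,\mathrm{Fr}_\ell^{-1}\mid V^*(1))$.
* For each $\rho<1$, the $c_m$ come from $H^1(\mathbf Q(m),T\otimes\mathcal H_\rho^\circ)$ after multiplication by a nonzero constant independent of $m$. Here $\mathcal H^\circ_\rho$ is the ring of functions bounded by $1$ on the closed discs of radius $\rho$.
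* At each prime above $p$, the class $c_m$ comes from the cohomology of $\mathcal D^+$.

### Previous results

The best result we know in this setting is the main theorem of Loeffler and Zerbes [LZ25, §7.5]. They assume that:

1. $V$ is odd and crystalline at $p$, and $\operatorname{rk}\mathcal D^+=\frac12\dim V+1$;
2. some $\tau\in G_{\mathbf Q_\infty}$ has $T/(\tau-1)T\cong\mathcal O$;
3. some $\gamma\in G_{\mathbf Q_\infty}$ has $V^{\gamma=1}=0$;
4. $T$ is residually irreducible of rank $>1$, and two cohomology groups of its Galois image vanish.

If $c_1$ is nonzero on every component of the character space, they prove
$$\operatorname{char}\widetilde H^2\ \big|\ \operatorname{char}\big(\widetilde H^1/\mathcal Hc_1\big)\cdot\mathcal E^1\mathcal E^2 .$$
The error terms come from the torsion in $H^1_{\rm Iw}(\mathcal D^-)$ and from $H^2_{\rm Iw}(\mathcal D^+)$. They conjecture that both can be omitted.

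The term $\mathcal E^2$ already occurs for $\mathcal D^+=\mathcal D$ in [Ka, Theorem 13.4], and for Greenberg conditions in [KLZ, §12.3]. These results, like those of [Ru, §2.3], also need an element $\tau$ with rank-one coinvariants. The recent theories of Bullach–Burns [BB] and Angurel [An] give finer integral information. They use Kolyvagin systems under large-image hypotheses, and do not address $(\varphi,\Gamma)$-module local conditions.

### New results

Our only hypotheses on $V$ are the following.

* **(H1)** $V$ is absolutely irreducible.
* **(H2)** Some $\gamma\in G_{\mathbf Q_\infty}$ has $V^{\gamma=1}=0$.

**Theorem A.** *Assume (H1) and (H2). Let $(c_m)$ be an analytic Euler system with local condition $\mathcal D^+$. Let $e\in\mathcal H$ be the idempotent of a character $\varepsilon$ of $\Gamma_{\rm tors}$, and put $r=\operatorname{rk}\mathcal D^+-\dim V^{\iota=\varepsilon(\iota)}$. Suppose that $ec_1\ne0$.*

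1. *The module $e\widetilde H^2$ is torsion, and $e\widetilde H^1$ has rank $r\ge1$.*
2. *If $r=1$, then*
$$\operatorname{char}\big(e\widetilde H^2\big)\ \big|\ \operatorname{char}\big(e\widetilde H^1/\mathcal H\,ec_1\big).$$
3. *For any $r$, we have $\operatorname{length}_\kappa\widetilde H^2\le\operatorname{length}_\kappa(\widetilde H^1/\mathcal Hc_1)_{\rm tors}$ at every character $\kappa$ in this component such that $H^0(\mathcal D^-(\kappa^{-1}))=H^2(\mathcal D^+(\kappa^{-1}))=0$.*

The hypotheses of [LZ25] imply (H1): they make $V$ irreducible, and its commutant is then a division algebra acting on the line $V/(\tau-1)V$. So part (2) proves the conjecture of Loeffler and Zerbes. It also removes their assumptions 2 and 4, and the requirement that $V$ be odd or crystalline.

Removing $\tau$ matters even for ordinary local conditions. No such $\tau$ exists for a Rankin–Selberg product of two forms with trivial character, but Theorem A applies (§8).

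Theorem A follows from Theorem B below, which treats families in any number of variables. As in the theorem of [LZ25], $p$ is inverted, so we claim nothing about $\mu$-invariants.

### Method

We patch cohomology along an ultrafilter, as Sweeting [Sw] and Loeffler–Zerbes do. As in the Taylor–Wiles method, we keep the whole group ring at each auxiliary prime, so each prime contributes a new variable. (Fouquet [Fo] combines Taylor–Wiles systems with Euler systems in a different way, ending with Kolyvagin's bound.)

The derivative of the Selmer complex in a new variable is a tame height pairing, in the sense of Mazur–Tate [MT] and Nekovář [Ne]. The main new point is that, at suitable points, these pairings span *all* bilinear forms. The patched complex is then a generic matrix, whose kernel is known. A first set of auxiliary variables makes the unsuitable points so sparse that they can be ignored.

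## 2. The theorem for families

### 2.1. Cramer vectors

Let $M$ be a $b\times a$ matrix over a commutative ring. For each set $J=\{j_0<\dots<j_b\}$ of columns, the vector
$$\sum_i(-1)^i\det(M_{J\setminus\{j_i\}})\,e_{j_i}$$
lies in $\ker M$. Let $\operatorname{Cr}(M)$ be the span of these vectors. It is zero if $a\le b$, and cyclic if $a=b+1$. Its elements have coordinates in $\operatorname{Fitt}_0(\operatorname{coker}M)$. After a base change, it is generated by the image of the original submodule.

The submodule $\operatorname{Cr}(M)$ is unaffected by changing bases or adding an identity block. Over a Noetherian local ring, a two-term complex of finite free modules is the sum of an identity block and a minimal complex. A quasi-isomorphism of minimal complexes is an isomorphism. So over such a ring, a perfect complex $C$ of amplitude $[1,2]$ has a well-defined submodule $\operatorname{Cr}(C)\subset H^1(C)$.

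We use two standard facts.

**(A1)** If the entries of $M$ are the variables of a polynomial ring over a field, then $\ker M=\operatorname{Cr}(M)$. For $a\le b$ the map is injective. For $a>b$ this is exactness of the Buchsbaum–Rim complex [Ei, Theorem A2.10]. The equality persists under flat base change.

**(A2)** Over a regular ring, the associated primes of a finitely generated module of projective dimension $\le1$ have height $\le1$. This follows from the Auslander–Buchsbaum formula.

### 2.2. Selmer complexes

We use the following results from [BC], [Li], [Po, §§1–2] and [KPX, §§2.2, 4.4]. Over an affinoid algebra, $\mathbf D_{\rm rig}$ is an exact tensor functor compatible with base change, and the Herr complex of $\mathbf D_{\rm rig}(V)$ computes Galois cohomology. The Herr complex of any $(\varphi,\Gamma)$-module is perfect of amplitude $[0,2]$ and commutes with derived base change. The same holds for the cohomology of $G_\Sigma$ and $G_{\mathbf Q_v}$. Over a field, Tate duality and the Euler characteristic formula hold for $(\varphi,\Gamma)$-modules.

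Let $R=\mathcal O[[Y_1,\dots,Y_s]]$ with $s\ge0$, and let $A=E\langle Y_1/p^h,\dots,Y_s/p^h\rangle$ with $h\ge1$. We work near the origin, so we may increase $h$ at will.

A *family* consists of a finite free $R$-module $\mathbf T$ with a continuous $G_\Sigma$-action, together with an exact sequence of $(\varphi,\Gamma)$-modules over $A$
$$0\to\mathcal D^+\to\mathbf D_{\rm rig}(\mathbf V)\to\mathcal D^-\to0,\qquad \mathbf V=\mathbf T\otimes_RA .$$
We require that $H^1(I_\ell,\mathbf V)$ be projective over $A$ for $\ell\in\Sigma\setminus\{p\}$.

Inertia cohomology at $\ell\neq p$ is computed by a two-term complex of finite projective modules. So $H^1(I_\ell,-)$ commutes with base change, and under our requirement so does $\mathbf V^{I_\ell}$. For $v\in\Sigma$ we obtain triangles $L_v^+\to R\Gamma(\mathbf Q_v,\mathbf V)\to L_v^-$, where
$$L_p^\pm=R\Gamma(\mathcal D^\pm),\qquad L_\ell^+=R\Gamma(\mathbf F_\ell,\mathbf V^{I_\ell}),\qquad L_\ell^-=R\Gamma(\mathbf F_\ell,H^1(I_\ell,\mathbf V))[-1].$$
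The same definitions apply after base change and unramified twist. The Selmer complex is
$$C=\operatorname{Cone}\Big(R\Gamma(G_\Sigma,\mathbf V)\to\bigoplus_{v\in\Sigma}L_v^-\Big)[-1].$$

Suppose that the fibre $V_0$ at the origin satisfies (H2). Then $V_0$ and $V_0^*(1)$ have no Galois invariants. By Poitou–Tate duality, the fibre of $C$ has cohomology only in degrees $1$ and $2$. Let $a$ and $b$ be the dimensions. Near the origin, $C$ is represented by $[A^a\to A^b]$, and the Euler characteristic formulas give
$$a-b=r:=\operatorname{rk}\mathcal D^+-\dim V_0^{\iota=1}.$$

Call a point $x$ *exceptional* if $H^0(\mathcal D_x^-)\ne0$ or $H^2(\mathcal D_x^+)\ne0$. This is a Zariski closed condition.

Let $\langle\cdot\rangle:\Gamma\to\mathcal O[[Y_1]]^\times$ be trivial on torsion and send a fixed generator of the pro-$p$ part to $1+pY_1$. Call a family *cyclotomic* if it is the twist by $\langle\cdot\rangle^{-1}$ of a family in the variables $Y_2,\dots,Y_s$.

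**Lemma 2.1.** *Let $\mathcal M$ be a $(\varphi,\Gamma)$-module over a finite extension of $E$. Only countably many continuous characters $\delta:\mathbf Q_p^\times\to\overline E^\times$ have $H^0(\mathcal M(\delta))\neq0$ or $H^2(\mathcal M(\delta))\ne0$.*

*Proof.* By duality it suffices to treat $H^0$. Among all finite extensions of scalars, choose a filtration of $\mathcal M$ by saturated submodules of maximal length. If $H^0(\mathcal M(\delta))\ne0$, the same holds for a graded piece. That piece has a saturated submodule of rank one, so it has rank one. A rank-one module is attached to a character, and its $H^0$ is nonzero only for the characters $z\mapsto z^{-i}$ with $i\ge0$ [Co]. ∎

Suppose that $G_{\mathbf Q_v}$ acts on $R[\Delta]$ through an unramified homomorphism to a finite abelian group $\Delta$. Put $\mathbf T[\Delta]=\mathbf T\otimes_R R[\Delta]$. A class in $H^1(\mathbf Q_v,\mathbf T[\Delta])$ *satisfies the local condition* if it maps to zero in $H^1$ of the corresponding twist of $L_v^-$ over $A[\Delta]$.

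Let $G_{\mathbf Q}$ act on $R[\Delta_m]$ by the inverse of the tautological character. An *Euler system* for the family is a collection $c_m\in H^1(G_{\Sigma\cup m},\mathbf T[\Delta_m])$ that satisfies the local conditions at all $v\in\Sigma$, and such that
$$c_{m\ell}\longmapsto\det\nolimits_{R[\Delta_m]}\big(1-\ell^{-1}\mathrm{Fr}_\ell\mid\mathbf T[\Delta_m]\big)\,c_m$$
under $\Delta_{m\ell}\to\Delta_m$. By Shapiro's lemma this is the usual norm relation.

**Theorem B.** *Let $(c_m)$ be an Euler system for a family whose fibre $V_0$ satisfies (H1) and (H2). Suppose that either*

* *(i) the origin is not exceptional, or*
* *(ii) the family is cyclotomic and $r=1$.*

*Then $c_1\in\operatorname{Cr}(C\otimes_AE[[Y_1,\dots,Y_s]])$.*

In both cases non-exceptional points exist, by Lemma 2.1 in case (ii). Hence $H^0(L_p^-)=0$, and $H^1(C)$ is a submodule of $H^1(G_\Sigma,\mathbf V)$ containing $c_1$. So the statement makes sense. For $s=0$, case (i) shows that $H^2(C)=0$ whenever $c_1$ is not torsion.

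### 2.3. Theorem B implies Theorem A

Fix a character $\kappa$ in the component of $e$, and enlarge $E$ to contain its values. Take $s=1$ and $\mathbf T=T\otimes R(\kappa^{-1}\langle\cdot\rangle^{-1})$. This is a cyclotomic family, and $V_0=V(\kappa^{-1})$ satisfies (H1) and (H2).

For $\ell\ne p$ the function $\langle\ell\rangle$ is nonconstant. So $H^1$ of $L^-_\ell$ vanishes, as does $H^1$ of its twists over $A[\Delta_m]$. The local conditions away from $p$ are therefore automatic, and $C$ is the base change of the Selmer complex of [LZ25, §7.2].

For $\rho$ close to $1$, the character $\kappa\langle\cdot\rangle$ maps $\mathcal H_\rho^\circ$ into $R$. So a fixed nonzero multiple of each $c_m$ lifts to $H^1(G_{\Sigma\cup m},\mathbf T[\Delta_m])$. The lifts satisfy the norm relations up to $p$-power torsion.

This torsion is a quotient of the invariants of $\mathbf T[\Delta_m]\otimes\mathbf Q_p/\mathbf Z_p$. Multiplying $\gamma$ by inertia elements at the primes dividing $m$, we can make it trivial in $\Delta_m$ without changing its action on $\mathbf T$. So the torsion is killed by the nonzero constant $\det(1-\gamma\mid T)$. After scaling by this constant we have an Euler system for the family.

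Near every $\kappa$, the sheaf $\widetilde H^1$ is a subsheaf of a free sheaf. The component is a connected disc, so $ec_1\ne0$ has a nonzero germ at each of its points.

Suppose that Theorem B applies at $\kappa$, and represent $C\otimes E[[Y_1]]$ by a matrix $M$. Then $0\ne c_1\in\operatorname{Cr}(M)$. So $a>b$ and $M$ has rank $b$. The coordinates of $c_1$ lie in $\operatorname{Fitt}_0(H^2)$, and $H^1=\ker M$ is a direct summand of $E[[Y_1]]^a$. Hence $c_1\in\operatorname{Fitt}_0(H^2)\cdot H^1$, which is the length inequality at $\kappa$.

Case (i) now gives (3). It also gives (1), because non-exceptional characters exist. Case (ii) gives (2). ∎

## 3. An identity principle for local conditions

The next result takes the place of the closedness results of [LZ25, Part 1]. It needs no crystalline or de Rham hypothesis.

Let $T$ be a finite free $\mathcal O$-module with a continuous $G_{\mathbf Q_p}$-action, and let $\mathbf D_{\rm rig}(T[1/p])\to\mathcal M$ be a morphism of $(\varphi,\Gamma)$-modules. Let $\Pi\cong\mathbf Z_p^k$, written multiplicatively, and put $\Omega=\mathcal O[[\Pi]]=\mathcal O[[X_1,\dots,X_k]]$. Let $G_{\mathbf Q_p}$ act on $\Omega$ by the unramified character sending Frobenius to an element $u\ne1$ of $\Pi$.

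A continuous character $\xi:\Pi\to\overline E^\times$ gives an unramified twist $\mathcal M_\xi$, in which $\varphi$ is multiplied by $\xi(u)^{-1}$. A class $w\in H^1(\mathbf Q_p,T\otimes\Omega)$ has an image $\bar w_\xi\in H^1(\mathcal M_\xi)$.

**Proposition 3.1.** *If $\bar w_\xi=0$ for all $\xi$ of finite order, then there is $0\ne F\in\Omega$ such that $\bar w_\xi=0$ whenever $\xi(F)\ne0$.*

Let $D(T)$ be Fontaine's $(\varphi,\Gamma)$-module over the $p$-adic completion of $\mathcal O((\pi))$. The next lemma is a variant of an estimate in [CC99].

**Lemma 3.2.** *The $\psi$-periodic elements of $D(T)$ lie in a $p$-adically complete $\mathcal O$-submodule $D^\circ$ of the overconvergent module, which is bounded on some annulus $\rho_0\le|\pi|<1$.*

*Proof.* For $\nu\ge1$, let $\mathbf A_\nu$ be the ring of sums $\sum_{j\ge0}(p/\pi^\nu)^jf_j$ with $f_j\in\mathcal O[[\pi]]$. Equivalently, the coefficient of $\pi^{-i}$ is divisible by $p^{\lceil i/\nu\rceil}$ for all $i>0$. This ring is $p$-adically complete, and closed in Fontaine's ring. The overconvergent ring is $\bigcup_\nu\mathbf A_\nu[1/\pi]$.

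The element $\varphi(\pi)/\pi^p$ is a unit of $\mathbf A_p$. So every element of $\pi^{-pn}\mathbf A_{p\nu}$ has the form $\varphi(\pi)^{-n}\sum_j\varphi(p/\pi^\nu)^jf_j$. Since $\psi$ preserves $\mathcal O[[\pi]]$,
$$\psi(\pi^{-pn}\mathbf A_\nu)\subset\psi(\pi^{-pn}\mathbf A_{p\nu})\subset\pi^{-n}\mathbf A_\nu .$$

By [CC98], $D(T)$ has a basis $(e_i)$ that is a basis of the overconvergent module. The same is then true of $(\varphi(e_i))$. Put $D_n=\bigoplus_i\pi^{-n}\mathbf A_\nu\varphi(e_i)$. Choose $\nu$ and $c\ge0$ such that all $e_i$ lie in $D_c$. Then
$$\psi(D_n)\subset D_{\lceil n/p\rceil+c}.$$

Put $D^\circ=D_{2c+2}$. For any $j$, each $y\in D(T)$ lies in some $D_n+p^jD(T)$. Hence $\psi^N(y)\in D^\circ+p^jD(T)$ for all large $N$. If $y$ is periodic, it lies in $\bigcap_j(D^\circ+p^jD(T))=D^\circ$. ∎

*Proof of Proposition 3.1.* **A bounded representative.** By local duality, $H^2_{\rm Iw}(\mathbf Q_p(\mu_{p^\infty}),T\otimes\Omega)$ is the module of coinvariants of $T(-1)\otimes\Omega$ under $G_{\mathbf Q_p(\mu_{p^\infty})}$. It is killed by $F_0=\det(1-ug\mid T\otimes\Omega)$, where $g$ is the action on $T$ of a Frobenius lift fixing $\mu_{p^\infty}$. Since $u\ne1$, we have $F_0\ne0$. By the descent sequence, $F_0w$ lifts to a class $y$ in $H^1_{\rm Iw}$.

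Fontaine's isomorphism $H^1_{\rm Iw}(-)\cong D(-)^{\psi=1}$ is functorial [CC99, Theorem II.1.3]. By Lang's theorem there is a unit of $W(\overline{\mathbf F}_p)\widehat\otimes\,\Omega$ on which Frobenius acts by $u^{-1}$. It identifies $D(T\otimes\Omega/J)$ with $D(T)\otimes\Omega/J$, compatibly for all quotients $\Omega/J$ that are finite over $\mathcal O$. The operator $\psi$ becomes $\psi\otimes u$.

The image of $y$ in $D(T)[\Pi/\Pi^{p^n}]$ is therefore fixed by $\psi^{p^n}\otimes1$. By Lemma 3.2,
$$y\in\varprojlim_nD^\circ[\Pi/\Pi^{p^n}]=D^\circ[[X_1,\dots,X_k]].$$
Map the coefficients of $y$ to $\mathcal M$. This gives elements $y_I\in\mathcal M$ that are uniformly bounded on each circle $|\pi|=\rho$ with $\rho$ near $1$. The element $y_\xi=\sum_Iy_I\,\xi(X)^I$ lies in $\mathcal M_\xi^{\psi=1}$. It represents $\xi(F_0)\bar w_\xi$, up to a nonzero normalising constant.

**The Tate pairing.** Put $\mathcal M^\vee=\mathcal M^*(1)$. Let $\{\,,\}$ be the residue pairing of $\mathcal M$ with $\mathcal M^\vee$, under which $\psi$ is adjoint to $\varphi$. Let $\gamma_0$ generate $\Gamma$. A Herr cocycle is a pair $(\alpha,\alpha')$ with $(\gamma_0-1)\alpha=(\varphi-1)\alpha'$.

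The cocycle attached to $y_\xi$ is $(y',y_\xi)$, where $y'=(\gamma_0-1)^{-1}(\varphi-1)y_\xi$ is killed by $\psi$. Its Tate pairing with a cocycle $(\alpha,\alpha')$ of $(\mathcal M_\xi)^\vee$ is a nonzero constant times
$$\{y_\xi,\gamma_0\alpha\}-\{y',\varphi\alpha'\}=\{y_\xi,\gamma_0\alpha\};$$
see [Li] or [KPX, §2.3].

**Interpolation.** Let $S=E\langle t,t^{-1}\rangle$. Let $\mathcal M^\vee_S$ be $\mathcal M^\vee\widehat\otimes S$ with $\varphi$ multiplied by $t$. (This twist is Chenevier's example of a family that does not come from a Galois representation; see [BC].) Its fibre at $t=\xi(u)$ is $(\mathcal M_\xi)^\vee$.

Its cohomology is finitely generated over the principal ideal domain $S$. So there is a nonzero polynomial $F_1\in\mathcal O[t]$ such that $H^1(\mathcal M_S^\vee)$ spans $H^1((\mathcal M_\xi)^\vee)$ whenever $F_1(\xi(u))\ne0$.

Take a cocycle $(\alpha,\alpha')$ of $\mathcal M_S^\vee$ and write $\gamma_0\alpha=\sum_{n\in\mathbf Z}\alpha_nt^n$. On a circle $|\pi|=\rho$ with $\rho$ near $1$, the $\alpha_n$ tend to zero and the $y_I$ are bounded. So
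$$\Phi=\sum_nu^n\sum_I\{y_I,\alpha_n\}X^I$$
lies in $\Omega[1/p]$. Its value at $\xi$ is the pairing above of $y_\xi$ with the specialised cocycle.

By hypothesis, $\Phi$ vanishes at all characters of finite order. So $\Phi=0$. By Tate duality, $\bar w_\xi=0$ whenever $\xi(F_0F_1(u))\ne0$. ∎

## 4. Patching

We return to the setting of Theorem B. Fix a non-principal ultrafilter $\mathcal U$ on $\mathbf N$. "Almost all $n$" and limits over $n$ refer to $\mathcal U$.

### 4.1. Patched cochains

Let $\Lambda$ be a complete Noetherian local ring with finite residue field of characteristic $p$, and let $N$ be a finite free $\Lambda$-module. Let $(G_n)$ be profinite groups. Suppose that, for each $j$, almost all $G_n$ act continuously on $N/\mathfrak m^jN$, compatibly in $j$. Define
$$K(N)=\varprojlim_j\ \prod\nolimits_{\mathcal U}C^\bullet(G_n,N/\mathfrak m^jN),$$
where $\prod_{\mathcal U}$ is the ultraproduct.

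**Lemma 4.1.** *The terms of $K(N)$ are completions of free $\Lambda$-modules, and $K(N)\otimes_\Lambda\Lambda'=K(N\otimes\Lambda')$ for finite local $\Lambda$-algebras $\Lambda'$.*

*Suppose that the groups $H^i(G_n,N/\mathfrak mN)$ have bounded order and vanish for $i>2$. Then $K(N)$ is homotopy equivalent to a complex of finite free modules in degrees $[0,2]$, and*
$$H^i(K(N))=\varprojlim_j\prod\nolimits_{\mathcal U}H^i(G_n,N/\mathfrak m^jN).$$

*Proof.* The functor $P\mapsto\prod_{\mathcal U}C^i(G_n,N\otimes P)$ is exact on finite $\Lambda/\mathfrak m^j$-modules. So it is the tensor product with a flat, hence free, $\Lambda/\mathfrak m^j$-module. Lifting bases successively in $j$ gives the first assertion.

Modulo $\mathfrak m$, choose a complement to the cocycles in each degree, and lift a basis of it. These lifts and their differentials topologically span a contractible subcomplex that is a direct summand in each degree. The quotient is finite free, and its ranks are the dimensions of the residual cohomology groups. The last formula follows because inverse limits of finite groups are exact. ∎

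### 4.2. Auxiliary primes

An *auxiliary prime* is a sequence $q=(q_n)$ of primes outside $\Sigma$ with $\lim q_n=1$ in $\mathbf Z_p$. We choose for each $n$:

* a decomposition group at $q_n$, and a Frobenius lift $\mathrm{Fr}_{q_n}$ in it;
* an isomorphism $\Delta_{q_n}\cong\mathbf Z_p/(q_n-1)$, giving a character $\chi_{q_n}$ of $G_{\mathbf Q}$;
* an inertia element $\sigma_{q_n}$ with $\chi_{q_n}(\sigma_{q_n})=1$.

The $\chi_{q_n}$ define a patched cocycle $\chi_q$ with values in $\mathbf Z_p$. We regard each $v\in\Sigma$ as a constant sequence.

Let $Q$ be a finite set of auxiliary primes whose $n$-th terms are distinct for each $n$. Put $m_n=\prod_{q\in Q}q_n$ and
$$R_Q=R[[X_q:q\in Q]],\qquad\mathbf T_Q=\mathbf T\otimes_RR_Q .$$
For each $j$ and almost all $n$, let $G_{\Sigma\cup m_n}$ act on $\mathbf T_Q/\mathfrak m^j$ by its action on $\mathbf T$, multiplied by $\prod_q(1+X_q)^{\chi_{q_n}}$.

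Write $K_Q(-)$ for patched cochains of the groups $G_{\Sigma\cup m_n}$, and $K_v(-)$ for those of the decomposition groups at $v_n$. We abbreviate $K_Q=K_Q(\mathbf T_Q)$.

For a finite $p$-primary $G_S$-module $N$, and $p\in S\subset S'$, there is the localisation sequence
$$\cdots\to H^i(G_S,N)\to H^i(G_{S'},N)\to\bigoplus_{\ell\in S'\setminus S}H^{i-1}(\mathbf F_\ell,N(-1))\to\cdots.\tag{4.1}$$
It gives the boundedness required in Lemma 4.1 for $K_Q$. The local groups have bounded cohomology too.

For $v\in\Sigma$, the limit of the actions makes $\mathbf T_Q$ a continuous representation of $G_{\mathbf Q_v}$. It is an unramified twist of $\mathbf T\otimes R_Q$. An ultrapower of a finite group is that group, so the diagonal maps give quasi-isomorphisms
$$R\Gamma(\mathbf Q_v,\mathbf T_Q)\simeq K_v(\mathbf T_Q),\qquad R\Gamma(G_\Sigma,\mathbf T)\simeq K_\emptyset .$$

The images of the $c_{m_n}$ define a class $c_Q\in H^1(K_Q)$, with $c_\emptyset=c_1$. Let $Q\subset Q'$, and put
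$$P=\prod_{q\in Q'\setminus Q}\det(1-\mathrm{Fr}_q\mid\mathbf T_Q)\in R_Q,$$
where $\mathrm{Fr}_q$ acts by the limit of the $\mathrm{Fr}_{q_n}$. Since $q_n\to1$, the sequence (4.1) and the norm relations give the following.

**Lemma 4.2.** *The cone of the inflation map $K_Q\to K_{Q'}\otimes_{R_{Q'}}R_Q$ has cohomology killed by $P$. The class $c_{Q'}$ specialises to the inflation of $Pc_Q$.* ∎

### 4.3. Chebotarev

Let $\mathcal G=\prod_nG_{\mathbf Q}$, regarded as an abstract group. It acts on $\mathbf T_Q$ and on $\mathbf Z_p(1)$ by taking limits. Let $\mathcal G^0$ be the kernel of the second action. It contains $\mathrm{Fr}_q=(\mathrm{Fr}_{q_n})$ and $\sigma_q=(\sigma_{q_n})$.

A cochain in $K^1_Q(N)$ defines a function $\mathcal G\to N$ by taking limits, and cocycles give cocycles. The function determines the cochain. Indeed, if the components modulo $\mathfrak m^j$ are nonzero for almost all $n$, choose elements $g_n$ at which they do not vanish.

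For $v\in\Sigma\cup Q$, Kummer theory gives a $\mathcal G$-equivariant homomorphism
$$\operatorname{ku}_v:\mathcal G^0\to\mathbf Z_p(1),\qquad g\mapsto\Big(\lim_n\ g_n(v_n^{1/p^j})/v_n^{1/p^j}\Big)_j .$$
Let $q$ be a further auxiliary prime. When $q_n\equiv1\bmod p^j$, the element $\mathrm{Fr}_{q_n}$ fixes $v_n^{1/p^j}$ exactly when $v_n$ is a $p^j$-th power modulo $q_n$. Therefore
$$\chi_q\text{ restricts to zero at }v\iff\operatorname{ku}_v(\mathrm{Fr}_q)=0.\tag{4.2}$$

**Lemma 4.3.** *Let $g\in\mathcal G^0$, and fix finitely many patched $1$-cochains for $Q$. There is an auxiliary prime $q$ such that $\mathrm{Fr}_q$ and $g$ have the same action on $\mathbf T_Q$, and the same values under these cochains and under all $\operatorname{ku}_v$ with $v\in\Sigma\cup Q$. It can be chosen termwise distinct from any finitely many given auxiliary primes.*

*Proof.* For each $n$, the $n$-th components of these data at levels $j\le n$ factor through a finite Galois extension containing $\mu_{p^n}$. By Chebotarev's theorem, there are infinitely many choices of $q_n$ and a decomposition group for which $\mathrm{Fr}_{q_n}=g_n$ on this extension. Since $g\in\mathcal G^0$, we have $q_n\to1$. ∎

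### 4.4. Local conditions

Write $R_Q=R[[\Pi]]$, where $\Pi\cong\mathbf Z_p^Q$ is generated by the $1+X_q$. For $v\in\Sigma$, let
$$\mathcal F_v(Q)\subset H^1(\mathbf Q_v,\mathbf T_Q)$$
consist of the classes whose image in $N_\Delta:=H^1(\mathbf Q_v,\mathbf T[\Delta])$ satisfies the local condition for every finite quotient $\Delta$ of $\Pi$.

**Lemma 4.4.** *(a) The localisation of $c_Q$ lies in $\mathcal F_v(Q)$.*

*(b) Let $Q\subset Q'$, and write $Z$ for the new variables. Suppose that $\chi_q$ restricts to zero at $v$ for all $q\in Q'\setminus Q$. Then $K_v(\mathbf T_{Q'})=K_v(\mathbf T_Q)[[Z]]$ and $\mathcal F_v(Q')\subset\mathcal F_v(Q)[[Z]]$.*

*Proof.* The classes satisfying the local condition form an $R$-submodule $N_\Delta^+$ of the finitely generated module $N_\Delta$. It is compact, hence closed. The image of $c_Q$ is the limit of the images of the $c_{m_n}$, which lie in $N_\Delta^+$. This proves (a).

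In (b), the first equality follows from the definition. Fix $\Delta$. A class in $\mathcal F_v(Q')$ maps to zero in $(N_\Delta/N_\Delta^+)[\Delta']$ for every finite quotient $\Delta'$ of $\mathbf Z_p^{Q'\setminus Q}$. So it maps to zero in the inverse limit $(N_\Delta/N_\Delta^+)[[Z]]$. ∎

## 5. The first set of auxiliary primes

Embed $G_{\mathbf Q}$ diagonally in $\mathcal G$. The map $\operatorname{ku}_p$ is nonzero on $G_{\mathbf Q_\infty}$, because $\mathbf Q(p^{1/p})$ is not abelian over $\mathbf Q$. We may assume that the element $\gamma$ of (H2) has $\operatorname{ku}_p(\gamma)\ne0$. If it does not, multiply it by $g^N$, where $\operatorname{ku}_p(g)\ne0$ and $N$ is so divisible that $g^N$ is close to the identity on $V_0$.

Fix $k\ge1$. By Lemma 4.3, choose a set $Q$ of $k$ auxiliary primes whose Frobenius elements agree with $\gamma$ on $\mathbf T$ and under $\operatorname{ku}_p$. By (4.2), Frobenius at $p$ acts on $R_Q$ by an element $u\ne1$ of $\Pi$.

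Put $B=A\langle X_q/p^h:q\in Q\rangle$. Twisting gives $\mathcal D_B^\pm$ and $L^\pm_{v,B}$, and hence a notion of exceptional point of $\operatorname{Sp}B$. Define
$$C_Q=\operatorname{Cone}\Big(K_Q\otimes_{R_Q}B\to\bigoplus_{v\in\Sigma}L^-_{v,B}\Big)[-1].$$
After increasing $h$, we may assume the following.

1. Every fibre of $\mathbf V$ is absolutely irreducible. This is an open condition, by Burnside's theorem.
2. For $q\in Q$, the element $\det(1-\mathrm{Fr}_q\mid\mathbf T_Q)$ is a unit of $B$. By Lemma 4.2, $C_Q\otimes^{\mathbf L}_BA\simeq C$.
3. $C_Q$ is represented by $[B^a\xrightarrow{M}B^b]$ in degrees $1,2$, with $M$ vanishing at the origin. Here $a,b$ are as in §2.2. In particular, they do not depend on $k$.
4. In case (i), $\operatorname{Sp}B$ has no exceptional points.

**Lemma 5.1.** *The exceptional locus in $\operatorname{Sp}B$ has codimension at least $2$. For $v\in\Sigma$, we have $H^0(L^-_{v,B})=0$, and $\mathcal F_v(Q)$ maps to zero in $H^1(L_{v,B}^-)$.*

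*Proof.* In case (i) the locus is empty. In case (ii), fix values of $Y_2,\dots,Y_s$. By Lemma 2.1, the pair $(Y_1,u)$ takes only countably many values on the exceptional locus in this fibre. So it is constant on each geometrically irreducible component. Since $u$ is a nonconstant function of the $X_q$, these components have codimension at least $2$ in the fibre. This holds for every fibre, and the first assertion follows.

Represent $L_{p,B}^-$ by projective modules $[L^0\to L^1\to L^2]$. The first map is split injective outside codimension $2$. So it is injective, and its cokernel is torsion-free by (A2). Thus $H^0(L_{p,B}^-)=0$ and $H^1(L^-_{p,B})$ is torsion-free.

Let $w\in\mathcal F_p(Q)$. Apply Proposition 3.1 over each point of $\operatorname{Sp}A$. It shows that $w$ maps to zero in $H^1(\mathcal D_x^-)$ for a Zariski dense set of $x\in\operatorname{Sp}B$. On a dense open set, the cohomology of $L_{p,B}^-$ is locally free and commutes with base change. So the image of $w$ in $H^1(L_{p,B}^-)$ is torsion, and therefore zero.

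For $\ell\ne p$, the complex $L^-_{\ell,B}$ lies in degrees $1,2$, and its $H^1$ embeds in $H^1(I_\ell,\mathbf V)\otimes_AB$. Let $N$ be the image of $H^1(I_\ell,\mathbf T)$ in $H^1(I_\ell,\mathbf V)$. A class in $\mathcal F_\ell(Q)$ restricts to zero in every $N[\Delta]$. So it restricts to zero in $\varprojlim N[\Delta]=N\otimes_RR_Q$, as required. ∎

By Lemmas 4.4 and 5.1, $c_Q$ lifts uniquely to a class
$$c_Q\in H^1(C_Q)=\ker M\subset B^a .$$
By Lemma 4.2, its reduction modulo $(X_q)_{q\in Q}$ is a unit multiple of $c_1\in H^1(C)$.

## 6. Making the Selmer complex generic

**Proposition 6.1.** *Let $x\in\operatorname{Sp}B$ be a non-exceptional point at which some $X_q$ is nonzero. Let $\widehat B$ be the completed local ring at $x$. Then $c_Q\in\operatorname{Cr}(C_Q\otimes_B\widehat B)$.*

Let $E'$ be the residue field at $x$, with integers $\mathcal O'$. Put $W^\circ=\mathbf T_Q\otimes_{R_Q}\mathcal O'$, $W=W^\circ[1/p]$ and $W^\vee=W^*(1)$. We write $K_Q(W)=K_Q(W^\circ)[1/p]$, and similarly for the other complexes. Fix a basis of $\mathbf Z_p(1)$, so that evaluation gives a pairing $(\,,):W\times W^\vee\to E'$.

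Since $x$ is not exceptional, $L^-_{v,B}\otimes\widehat B$ is represented by a complex $L_v$ of finite free modules in degrees $1,2$. By Lemma 4.1, the local condition is represented by an $R_Q$-linear chain map $\theta_v:K_v(\mathbf T_Q)\to L_v$. Put $L=\bigoplus_{v\in\Sigma}L_v$.

We realise $C_Q\otimes\widehat B$ as the complex of pairs $(w,l)\in(K_Q^i\otimes\widehat B)\oplus L^{i-1}$, with
$$d(w,l)=\big(dw,\ (\theta_v(w|_v))_v-dl\big).$$
Let $C_x$ be its fibre. Put $a'=\dim H^1(C_x)$ and $b'=\dim H^2(C_x)$. Note that $H^1(C_x)$ injects into $H^1(K_Q(W))$.

### Step 1. Duality

Define the compactly supported complex
$$K_{c,Q}(W^\circ)=\operatorname{Cone}\Big(K_Q(W^\circ)\to\bigoplus_{v\in\Sigma\cup Q}K_v(W^\circ)\Big)[-1].$$
Its $2$-cocycles are the tuples $\omega=(w,(w_v))$ with $dw=0$ and $dw_v=w|_v$.

At each finite level, Poitou–Tate duality [Ne, §§5.3–5.4] gives a perfect pairing between $H^2_c$ of a module and $H^1$ of its Tate dual. It is given by
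$$\langle\omega,\eta\rangle=\sum_v\operatorname{inv}_v\big(w_v\cup\eta|_v-\epsilon|_v\big),\qquad d\epsilon=w\cup\eta .\tag{6.1}$$
The global cochain $\epsilon$ exists because the Galois groups have $p$-cohomological dimension at most $2$.

Take ultraproducts and inverse limits. This gives a pairing that is $\mathcal O'$-valued on integral classes and compatible with reduction. After inverting $p$, it is a perfect pairing
$$H^2(K_{c,Q}(W))\times H^1(K_Q(W^\vee))\to E'.$$
Indeed, for a perfect complex $K$ over $\mathcal O'$, the map $H^i(K)/p^j\to H^i(K/p^j)$ is injective with cokernel of bounded order.

There is a map $K_{c,Q}(W)\to C_x$, given by
$$\omega\mapsto\bar\omega=(w,(\theta_vw_v)_{v\in\Sigma}).$$
Its cone is the sum of the fibres $L^+_{v,x}$ for $v\in\Sigma$ and the complexes $K_q(W)$ for $q\in Q$. All of these have zero $H^2$. At $p$ this holds because $x$ is not exceptional. At $q\in Q$ it follows from local duality and condition 2 of §5. So the map is surjective on $H^2$.

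Choose a basis $\phi_1,\dots,\phi_{b'}$ of $H^2(C_x)^*$. There are then cocycles $\eta_j\in K_Q^1(W^\vee)$, with linearly independent classes, such that
$$\phi_j(\bar\omega)=\langle\omega,\eta_j\rangle .\tag{6.2}$$
Also choose cocycles $(z_i,l_i)$, for $1\le i\le a'$, representing a basis of $H^1(C_x)$. The classes of the $z_i$ are linearly independent.

### Step 2. A scalar

Choose $q\in Q$ with $X_q(x)\ne0$, and put $\sigma=\sigma_q\,\iota\sigma_q\iota^{-1}\in\mathcal G^0$. It acts on $W$ by the scalar $\lambda=(1+X_q(x))^2$, and on $W^\vee$ by $\lambda^{-1}$. Since $0<|X_q(x)|\le|p|$, the scalar $\lambda$ has infinite order and $\lambda^{p^N}\to1$. Since $\iota$ acts by $-1$ on $\mathbf Z_p(1)$, every $\operatorname{ku}_v$ vanishes on $\sigma$.

Subtracting coboundaries, we arrange that $z_i(\sigma)=0$ and $\eta_j(\sigma)=0$. Scaling our bases, we arrange that the $z_i$ and $\eta_j$ are integral.

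Let $\mathcal N\subset\mathcal G^0$ consist of the elements that act trivially on $W$ and are killed by $\operatorname{ku}_v$ for all $v\in\Sigma\cup Q$. It is a normal subgroup of $\mathcal G$. For $g,g'\in\mathcal N$, define the $a'\times b'$ matrix
$$\mathsf B(g,g')=\big((z_i(g),\eta_j(g'))\big)_{i,j}.$$
It is additive in each variable.

### Step 3. The matrices $\mathsf B(g,g)$ span all matrices

For any $g\in\mathcal G$, the commutator $[\sigma,g]=\sigma g\sigma^{-1}g^{-1}$ lies in $\mathcal N$. Let $z$ be a $W$-valued cocycle with $z(\sigma)=0$. Applying $z$ to $[\sigma,g]g\sigma=\sigma g$ gives
$$z([\sigma,g])=(\lambda-1)z(g).$$
So the $z_i$ restrict to linearly independent $\mathcal G$-equivariant homomorphisms $\mathcal N\to W$.

The $\mathcal G$-module $W$ is absolutely irreducible, because the diagonal $G_{\mathbf Q}$ acts on it by a character twist of a fibre of $\mathbf V$. So a proper submodule of $W^{a'}$ is killed by a nonzero linear combination of the projections. It follows that the vectors $(z_i(g))_i$, for $g\in\mathcal N$, span $W^{a'}$. In the same way, the vectors $(\eta_j(g))_j$ span $(W^\vee)^{b'}$. Hence the $\mathsf B(g,g')$ span all matrices.

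The span of the matrices $\mathsf B(g,g)$ contains $\mathsf B(g,g')+\mathsf B(g',g)$. Replacing $g$ by $\sigma g\sigma^{-1}$, it also contains $\lambda\mathsf B(g,g')+\lambda^{-1}\mathsf B(g',g)$. Since $\lambda\ne\lambda^{-1}$, it contains $\mathsf B(g,g')$. This proves the claim.

### Step 4. The second set of auxiliary primes

Put $t=a'b'$. Choose $g_1,\dots,g_t\in\mathcal N$ such that the integral matrices $\mathsf B(g_\alpha,g_\alpha)$ form a basis over $E'$. Choose $N$ so large that $\mu=\lambda^{p^N}-1$ has smaller absolute value than the determinant of this basis. Then $\mu\neq0$, and any $t$ matrices congruent modulo $\mu$ to unit multiples of these also form a basis.

Apply Lemma 4.3 to each element $g_\alpha\sigma^{p^N}$, with the cocycles $z_i$ and $\eta_j$. We obtain new auxiliary primes $q^1,\dots,q^t$. For $q=q^\alpha$:

* $\mathrm{Fr}_q$ acts on $W$ as $1+\mu$;
* $z_i(\mathrm{Fr}_q)=z_i(g_\alpha)$ and $\eta_j(\mathrm{Fr}_q)=\eta_j(g_\alpha)$;
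* $\chi_q$ restricts to zero at every $v\in\Sigma\cup Q$, by (4.2).

Put $Q'=Q\cup\{q^1,\dots,q^t\}$, with new variables $Z_1,\dots,Z_t$. By Lemma 4.4(b), each $\theta_v$ extends coefficientwise to a chain map $K_v(\mathbf T_{Q'})\to L_v[[Z]]$. Define a perfect complex over $\widehat B[[Z]]$ by
$$C'=\operatorname{Cone}\big(K_{Q'}\otimes_{R_{Q'}}\widehat B[[Z]]\to L[[Z]]\big)[-1].$$
By Lemmas 4.4 and 5.1, $c_{Q'}$ lifts to a class $c'\in H^1(C')$.

The Euler factor at each new prime has the nonzero value $(-\mu)^{\dim W}$ at $x$. By Lemma 4.2, inflation identifies $C_Q\otimes\widehat B$ with $C'/(Z)$, and $c'$ reduces to a unit multiple of $c_Q$. In particular, $C'$ has a minimal model
$$\big[\widehat B[[Z]]^{a'}\xrightarrow{M'}\widehat B[[Z]]^{b'}\big].$$

### Step 5. The derivatives of $M'$

Fix $\alpha$, and write $q=q^\alpha$ and $g=g_\alpha$. Let $\beta_\alpha:H^1(C_x)\to H^2(C_x)$ be the value of $\partial M'/\partial Z_\alpha$ at the closed point. It is the connecting map for $C'\otimes E'[Z_\alpha]/(Z_\alpha^2)$.

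Over this ring the Galois action is multiplied by $1+Z_\alpha\chi_q$, while $L$ and the $\theta_v$ are constant. So
$$\beta_\alpha(z_i,l_i)=(\chi_q\cup z_i,\,0).$$
This cocycle is already defined for the set $Q^+=Q\cup\{q\}$. Inflation identifies the versions of $C_x$ formed with $Q$, $Q^+$ and $Q'$, so we may compute with $Q^+$.

We first check that (6.2) remains true for $\omega\in H^2(K_{c,Q^+}(W))$. Let $(w,(w_v))$ be a $2$-cocycle of $K_{c,Q}(W)$. Since $\widehat{\mathbf Z}$ has cohomological dimension $1$, there is an unramified cochain $w_q$ with $dw_q=w|_q$. Adding it gives a cocycle of $K_{c,Q^+}(W)$. The new term in (6.1) is the invariant of an unramified $2$-cocycle, which is zero. So (6.2) holds for such cocycles. They represent every class, because $K_q(W)$ is acyclic and $K_Q(W)\to K_{Q^+}(W)$ is a quasi-isomorphism.

Now put $w_i=z_i(g)\in W^\circ$. At $q$ we have $\mu z_i|_q=dw_i$, since both sides are unramified cocycles with the same value at $\mathrm{Fr}_q$. Therefore
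$$\omega_i=\big(\mu\,\chi_q\cup z_i,\ \ (0)_{v\in\Sigma\cup Q},\ \ -\chi_q\cup w_i\big)$$
is an *integral* $2$-cocycle of $K_{c,Q^+}(W^\circ)$. Its image in $H^2(C_x)$ is $\mu\beta_\alpha(z_i,l_i)$.

Modulo $\mu$, only the component of $\omega_i$ at $q$ survives, and we may take $\epsilon=0$ in (6.1). Hence
$$\mu\,\phi_j\big(\beta_\alpha(z_i,l_i)\big)=\langle\omega_i,\eta_j\rangle\equiv-\operatorname{inv}_q(\chi_q\cup w_i\cup\eta_j)\pmod\mu .$$
Modulo $\mu$, the cocycle $w_i\cup\eta_j$ is the unramified homomorphism sending $\mathrm{Fr}_q$ to $(z_i(g),\eta_j(g))$. The character $\chi_q$ is surjective on inertia. By local class field theory, its cup product with an unramified homomorphism has invariant equal to the value of that homomorphism at Frobenius, times a fixed unit of $\mathbf Z_p$. Thus
$$\Big(\mu\,\phi_j\big(\beta_\alpha(z_i,l_i)\big)\Big)_{i,j}\equiv(\text{unit})\cdot\mathsf B(g_\alpha,g_\alpha)\pmod\mu .$$
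By the choice of $\mu$, the maps $\beta_1,\dots,\beta_t$ form a basis of $\operatorname{Hom}(H^1(C_x),H^2(C_x))$.

### Step 6. Conclusion

Let $T_{ji}$ be $a'b'$ variables. Consider the continuous $\widehat B$-algebra map
$$\widehat B[[T_{ji}]]\to\widehat B[[Z]],\qquad T_{ji}\mapsto M'_{ji}.$$
By Step 5 it is surjective on cotangent spaces. Both rings are complete regular local rings, with the same dimension and residue field. So it is an isomorphism.

Thus $M'$ is a flat base change of the generic matrix. By (A1), $c'\in\ker M'=\operatorname{Cr}(M')$. Setting $Z=0$ gives $c_Q\in\operatorname{Cr}(C_Q\otimes\widehat B)$. This proves Proposition 6.1. ∎

## 7. Proof of Theorem B

**Case (ii).** Take $k=2$ in §5. Since $a=b+1$, the module $\operatorname{Cr}(M)$ is generated by a single vector $\delta\in B^a$.

Consider the image of $c_Q$ in $B^a/B\delta$. By Proposition 6.1, it is supported on the union of the exceptional locus and the locus where both $X_q$ vanish. By Lemma 5.1, this union has codimension at least $2$. But $B^a/B\delta$ has projective dimension at most $1$. By (A2), the image is zero.

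So $c_Q\in B\delta$. Setting $X=0$ gives the theorem.

**Case (i).** Fix $N\ge1$. In §5, take
$$k>(ab+a)\dim_E\big(E[Y]/(Y)^N\big).$$
Expand $M=\sum_IM_I(X)Y^I$ and $c_Q=\sum_Ic_I(X)Y^I$. The conditions
$$M_I(X)=M_I(0),\qquad c_I(X)=c_I(0)\qquad(|I|<N)$$
are fewer than $k$ analytic equations on a $k$-dimensional polydisc, and they hold at $X=0$. By Krull's height theorem they have a solution $\xi\ne0$, defined over a finite extension $E'$ of $E$.

Apply Proposition 6.1 at the point $(Y,X)=(0,\xi)$. Then set $X=\xi$ and reduce modulo $(Y)^N$. By the choice of $\xi$, this gives
$$c_Q(Y,0)\in\operatorname{Cr}\big(M(Y,0)\big)\quad\text{over }E'[Y]/(Y)^N.$$
By linear algebra the same holds over $E[Y]/(Y)^N$.

Now $M(Y,0)$ is a minimal model of $C\otimes E[[Y]]$, and $c_Q(Y,0)$ is a unit multiple of $c_1$. Minimal models are unique up to isomorphism. So in any fixed minimal model,
$$c_1\in\operatorname{Cr}(C\otimes E[[Y]])+(Y)^NE[[Y]]^a\quad\text{for every }N.$$
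Krull's intersection theorem completes the proof. ∎

## 8. Rankin–Selberg products

**Corollary 8.1.** *Let $f,g$ be non-CM newforms of distinct weights $\ge2$, or the newforms of two non-CM elliptic curves over $\mathbf Q$ that are not geometrically isogenous. Let $p$ be any odd prime, and put $V=(V_f\otimes V_g)^*$. Let $(c_m)$ be an analytic Euler system for $V$ with a local condition $\mathcal D^+$ of rank $3$. On each component where $c_1\ne0$, the module $\widetilde H^2$ is torsion and*
$$\operatorname{char}\widetilde H^2\ \big|\ \operatorname{char}\big(\widetilde H^1/\mathcal Hc_1\big).$$

*Proof.* By [Ri], the Zariski closure of each of the two Galois images contains $\mathrm{SL}_2$. By Goursat's lemma, the closure of the joint image contains $\mathrm{SL}_2\times\mathrm{SL}_2$, unless the adjoint representations become isomorphic on an open subgroup. In the first case the Hodge–Tate weights exclude this. In the second case it is excluded by the theorems of Serre and Faltings on pairs of elliptic curves. This gives (H1).

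Since $\Gamma$ is abelian, the closure of the image of $G_{\mathbf Q_\infty}$ also contains $\mathrm{SL}_2\times\mathrm{SL}_2$. The element $(1,-1)$ has no fixed vector in $V$, and this is a Zariski open condition. This gives (H2). Finally $r=3-2=1$, so Theorem A applies. ∎

The Beilinson–Flach classes form such an Euler system under the local hypotheses at $p$ of [LZ16, §8.1]; see [LZ16, Theorems 7.1.2 and 8.1.4]. For these classes, [LZ25, §9] proves the divisibility under the large-image Hypothesis (BI) of [KLZ].

That hypothesis always fails when the characters of $f$ and $g$ have trivial product. In that case $G_{\mathbf Q_\infty}$ acts through $\mathrm{SO}_4$, so the fixed space of every element has even dimension and no $\tau$ exists. Corollary 8.1 includes these pairs.
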